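\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{{\vec{s}}}
\newcommand{\ft}{{\vec{t}}}
\newcommand{\one}{\vec{1}}
\newcommand{\Sss}{\Sigma_{\mathrm{ss}}}
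\newcommand{\Sord}{\Sigma_{\mathrm{ord}}}
\newcommand{\col}{\mathrm{Col}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\hE}{\widehat{E}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\begin{document}

\title[Mordell--Weil groups over $\Zp$-extensions of totally imaginary fields]{Mordell--Weil groups of elliptic curves with supersingular reduction over $\Zp$-extensions of totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally imaginary number field, $p\ge\max(5,[F:\QQ])$ a prime that splits completely in $F$, and $E/F$ an elliptic curve with good supersingular reduction above $p$. We prove that $E(F_\infty)$ is finitely generated for uncountably many $\Zp$-extensions $F_\infty/F$, and for a non-empty open set of them when $F/\QQ$ is Galois. Nothing is assumed about Selmer groups, Tate--Shafarevich groups or modularity. The method also applies to curves of mixed-reduction type, and it gives a partial result for the cyclotomic $\Zp$-extension. When $F/\QQ$ is Galois, we show moreover that the finiteness of Tate--Shafarevich groups forces at least half of the multiply signed Selmer modules over the compositum of all $\Zp$-extensions to be torsion.
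\end{abstract}

\subjclass[2020]{11R23 (primary); 11G05 (secondary)}
\keywords{Iwasawa theory, elliptic curves, Mordell--Weil groups, supersingular primes, signed Selmer groups}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $F$ and let $p$ be an odd prime. We suppose that $E$ has good reduction at each member of the set $\Sigma_p$ of primes of $F$ above $p$. Write $\Sss$ and $\Sord$ for the subsets where the reduction is supersingular and ordinary, and $a_v$ for the trace of Frobenius at $v\in\Sigma_p$. The following hypotheses are in force in the whole article:
\begin{itemize}
\item[(H1)] If $v\in\Sss$, then $F_v=\Qp$ and $a_v=0$;
\item[(H2)] $1\le|\Sss|\le p$.
\end{itemize}
Both hold if $\Sss\ne\emptyset$ and $p\ge\max(5,[F:\QQ])$ splits completely in $F$.

The $\Zp$-extensions of $F$ are the points of the projective space $\PP(\cH)$, where $\cH=\Hom_{\mathrm{cont}}(G_F,\Qp)$. We give this space its $p$-adic topology, as in Greenberg \cite{Gr73}. The compositum of all $\Zp$-extensions is denoted by $\widetilde F$, and the layers of a given $\Zp$-extension $F_\infty$ by $F_n$.

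The question of whether $E(F_\infty)$ is finitely generated goes back to Mazur \cite{Ma72,Ma83}. The answer is conjectured to be positive for the cyclotomic extension, and it can be negative for anticyclotomic ones \cite{Co,Va}. Our main result shows that in the supersingular case, every totally imaginary field has $\Zp$-extensions for which it is positive.

\begin{lthm}\label{thm:A}
Suppose that $F$ is totally imaginary and that $\Sss=\Sigma_p$. Then $E(F_\infty)$ is finitely generated for uncountably many $\Zp$-extensions $F_\infty$ of $F$.
\end{lthm}

For a curve defined over $\QQ$ and an abelian field $F$, the cyclotomic extension has this property by Kato \cite{Ka} and Rohrlich \cite{Ro}. Over a general number field no Euler system is available, and the results that we know of start from a hypothesis on Selmer groups. Mazur \cite{Ma72} assumes that the Selmer group is cotorsion, which holds if it is finite over $F$. Iovita and Pollack \cite{IP} study $\Zp$-extensions of fields in which a supersingular prime splits completely, under hypotheses of a similar kind. Lei and Lim \cite{LL} bound the ranks of a curve of mixed-reduction type in the cyclotomic tower, provided that all its multiply signed Selmer groups are cotorsion, and they ask about other $\Zp$-extensions. See \cite{LP,DR,IL,Li} for further work in these directions.

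In Theorem~\ref{thm:A}, the only conditions on $E$ are local ones at $p$. The rank of $E(F)$ is arbitrary, and $E$ need not descend to a subfield of $F$.

Theorem~\ref{thm:A} is a case of the following result on curves of mixed-reduction type. Let $\rho$ be the $\Zp$-rank of the subgroup of $\Gal(\widetilde F/F)$ generated by the inertia groups of the primes in $\Sss$.

\begin{lthm}\label{thm:B}
\begin{itemize}
\item[(a)] If $2\rho\ge|\Sss|+2$, then $E(F_\infty)$ is finitely generated for uncountably many $\Zp$-extensions $F_\infty$ of $F$. The inequality holds if $F$ is a CM field in which $p$ splits completely and $|\Sss|\ge2$.
\item[(b)] If $F$ is a totally imaginary Galois extension of $\QQ$ and $|\Sss|$ is even, then $E(F_\infty)$ is finitely generated for all $F_\infty$ in a non-empty open subset of $\PP(\cH)$.
\end{itemize}
\end{lthm}

When there is a single supersingular prime, we obtain information on a prescribed extension of an arbitrary number field, but only at every second layer.

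\begin{lthm}\label{thm:C}
Suppose that $\Sss=\{v\}$ and let $F_\infty$ be a $\Zp$-extension of $F$ in which $v$ ramifies, for instance the cyclotomic one. Then $\rank E(F_n)=\rank E(F_{n-1})$ for all large even $n$, or for all large odd $n$.
\end{lthm}

Our last result concerns the cotorsion hypothesis itself. In \S\ref{S:selmer} we define compact analogues of the multiply signed Selmer groups of \cite{LL}, one for each choice of signs.

\begin{lthm}\label{thm:D}
Suppose either that $F$ is a totally imaginary Galois extension of $\QQ$ and $L=\widetilde F$, or that $|\Sss|=1$ and $L$ is the cyclotomic $\Zp$-extension of $F$. Assume that $\sha(E/L')[p^\infty]$ is finite for all finite extensions $L'$ of $F$ in $L$. Then each of the $2^{|\Sss|}$ signed Selmer modules over $L$ has rank at most one, and at least half of them are torsion. In the first case, for all $F_\infty$ outside a hypersurface of $\PP(\cH)$,
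\[
\rank E(F_n)-\rank E(F_{n-1})\in\{0,\ p^n-p^{n-1}\}\qquad\text{for }n\gg0.
\]
\end{lthm}

The proofs rest on two observations. A character of a multiple $\Zp$-extension has a sign at each supersingular prime where it ramifies, determined by the parity of its conductor exponent. Call a vector of signs \emph{active} if the characters with these signs that occur in the Mordell--Weil group are Zariski dense. The first observation is that two active vectors cannot differ at exactly one prime. Besides duality, this uses only the fact that a point of infinite order has a non-zero $p$-adic logarithm. It follows that if the number of primes is even, then some two opposite vectors are both inactive.

Along a single $\Zp$-extension, the signs alternate between two opposite vectors. The second observation is that all pairs of opposite vectors arise in this way in a suitable family of $\Zp$-extensions, once the inequality of Theorem~\ref{thm:B}(a) holds. For a totally imaginary field, this inequality is exactly the bound $\dim\cH\ge r_2+1$ of class field theory.

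\begin{remark}
We do not prove Mazur's conjecture on the cyclotomic $\Zp$-extension. The argument does not tell which pair of opposite vectors is inactive, so it exhibits no particular extension satisfying Theorem~\ref{thm:A}. It gives nothing when all primes above $p$ are ordinary.
\end{remark}

The article is organized as follows. In \S\ref{S:local}, we construct plus and minus Coleman maps in the generality that we need. In \S\ref{S:selmer}, we define the signed Selmer modules and prove the first observation. The second observation, in which $E$ plays no role, is proved in \S\ref{S:parity}. The four theorems are deduced in \S\ref{S:proofs}.

\subsection{Notation}\label{S:notation}

Let $T$ be the $p$-adic Tate module of $E$ and $V=T\otimes\Qp$. For $w\in\Sord$, let $\widetilde T$ and $\widetilde V$ be their unramified quotients of rank one. Let $\Sigma$ consist of the archimedean places, the primes above $p$ and the bad primes of $E$, and let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$.

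Let $\Gamma\cong\Zp^k$ and $\Lambda=\Zp[[\Gamma]]$. A \emph{character} of $\Gamma$ is always a continuous homomorphism $\chi:\Gamma\to\Qpb^\times$ of finite order, which we extend to a ring homomorphism on $\Lambda$. A set of characters is \emph{dense} if no non-zero element of $\Lambda$ is killed by all of them.

Suppose that $G$ is $G_\Sigma$ or a decomposition group at a finite prime, and that a continuous homomorphism $G\to\Gamma$ is given. We put $T_\Gamma=T\otimes\Lambda$, where $g\in G$ acts on $\Lambda$ through the inverse of its image, and $V_\chi=V\otimes\Qpb(\chi^{-1})$. The modules $\widetilde T_\Gamma$ and $\widetilde V_\chi$ are defined likewise. The image of $z\in H^1(G,T_\Gamma)$ in $H^1(G,V_\chi)$ is written $z_\chi$.

If $\chi$ factors through the Galois group of a finite abelian extension $L'/F$, then $H^1(F_w,V_\chi)$ is the $\chi$-eigenspace of $\bigoplus_{u\mid w}H^1(L'_u,V)\otimes\Qpb$. We write $H^1_f(F_w,V_\chi)$ for the $\chi$-eigenspace of the span of the Kummer classes, and we use the same notation for characters of a local Galois group. We shall use three standard facts.

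\begin{itemize}
\item[(F1)] Let $R$ be a complete noetherian local ring with finite residue field of characteristic $p$, and $M$ a finite free $R$-module with a continuous action of $G$. Then $R\Gamma(G,M)$ is a perfect complex, and its formation commutes with derived base change along local homomorphisms of such rings \cite[Proposition~1.6.5]{FK}.
\item[(F2)] If $w\nmid p$, then $H^1(F_w,V_\chi)=0$. If $w\mid p$, then $H^1_f(F_w,V_\chi)$ has dimension $[F_w:\Qp]$ and is the exact annihilator of $H^1_f(F_w,V_{\chi^{-1}})$ under the Tate pairing. If $w\in\Sord$, it is the kernel of $H^1(F_w,V_\chi)\to H^1(F_w,\widetilde V_\chi)$. See \cite[\S2]{Gr99}.
\item[(F3)] If $v\in\Sss$ and $\bigcup_n K_n$ is a ramified $\Zp$-extension of $F_v$, then $\varprojlim_n E(K_n)\widehat\otimes\Zp=0$, the limit being taken with respect to the traces. By Tate duality, this is the vanishing of $H^1(\bigcup_n K_n,E)[p^\infty]$, proved by Coates and Greenberg \cite[\S\S3--4]{CG}.
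\end{itemize}

\section{Coleman maps at supersingular primes}\label{S:local}

In this section we fix $v\in\Sss$ and regard $E$ as a curve over $F_v=\Qp$. The construction below is that of Kobayashi \cite[\S8]{Ko}, carried out over unramified extensions as in work of B.~D.~Kim \cite{Ki}; see also \cite{IP}. We give the proofs, since we need the maps for an arbitrary multiple $\Zp$-extension, with no condition on how $v$ decomposes in it.

\subsection{Local points}

Let $k_m$ be the unramified extension of $\Qp$ of degree $p^m$, with ring of integers $\cO_m$, Galois group $U_m$ and Frobenius $\sigma$. Let $k_{m,n}$ be the $n$-th layer of the cyclotomic $\Zp$-extension of $k_m$. Put $G_{m,n}=\Gal(k_{m,n}/\Qp)$ and $\cG=\varprojlim G_{m,n}\cong\Zp^2$. Thus $\cG$ is the maximal abelian pro-$p$ quotient of $G_{\Qp}$. Fix a topological generator $\gamma$ of its inertia subgroup. A character $\chi$ of $\cG$ has \emph{level} $i$ if $\chi(\gamma)$ has order $p^i$.

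Choose $y_m\in\cO_m$ with $y_0=1$ and $\Tr_{k_{m+1}/k_m}y_{m+1}=y_m$. The module $\cO_m$ is free of rank one over the local ring $\Zp[U_m]$, and $y_m$ generates it because its trace is a unit.

Choose primitive $p^i$-th roots of unity $\zeta_{p^i}$ with $\zeta_{p^{i+1}}^p=\zeta_{p^i}$. For $i\ge1$, let $\eta_i$ be the trace of $\zeta_{p^{i+1}}$ to $k_{0,i}$. It is congruent to $p-1$ modulo the maximal ideal, hence non-zero, and its trace to $k_{0,i-1}$ vanishes. As the cyclotomic polynomials of $p$-power order are irreducible over $\Qp$, the characters of $\Gal(k_{0,i}/\Qp)$ at which $\eta_i$ has a non-zero component are exactly those of level $i$.

We write $\log$ for the logarithm of the formal group $\hE$.

\begin{lemma}\label{lem:points}
For $m\ge0$ and $n\ge1$, there is a point $d_{m,n}\in\hE(k_{m,n})$ such that
\[
\log d_{m,n}\equiv\sum_{0\le j<n/2}(-p)^{-j}\,y_m^{\sigma^{2j-n}}\,\eta_{n-2j}\pmod{k_m}.
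\]
\end{lemma}

\begin{proof}
Consider the following condition on a power series $h\in Yk_m[[Y]]$:
\begin{equation}\label{eq:type}
h(Y)+p^{-1}h^{\sigma^2}(Y^{p^2})\in\cO_m[[Y]].
\end{equation}
The functional equation lemma \cite[\S2.2]{Ha} says that if $h_1$ and $h_2$ satisfy \eqref{eq:type} and $h_1'(0)=1$, then $h_1^{-1}\circ h_2\in Y\cO_m[[Y]]$. To verify \eqref{eq:type}, we use a consequence of Taylor's formula: if $h'\in\cO_m[[Y]]$ and $a,b\in Y\cO_m[[Y]]$ are congruent modulo $p$, then $h(a)-h(b)\in p\cO_m[[Y]]$.

Since $a_v=0$, the square of the Frobenius endomorphism of the reduced curve is $[-p]$. Hence $[-p](Y)\equiv Y^{p^2}\pmod p$, and $\log$ satisfies \eqref{eq:type}. Next, put
\[
h(Y)=\sum_{j\ge0}(-p)^{-j}\,y_m^{\sigma^{2j-n}}\big((1+Y)^{p^{2j}}-1\big).
\]
The sum converges uniformly on closed discs of radius less than one. We have $h'\in\cO_m[[Y]]$ and
\[
h(Y)+p^{-1}h^{\sigma^2}\big((1+Y)^{p^2}-1\big)=y_m^{\sigma^{-n}}Y,
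\]
so $h$ satisfies \eqref{eq:type} as well. The value of $\log^{-1}\circ\, h$ at $\zeta_{p^{n+1}}-1$ is therefore a point of $\hE(k_m(\zeta_{p^{n+1}}))$ with logarithm $h(\zeta_{p^{n+1}}-1)$. Its trace to $k_{m,n}$ has the required property.
\end{proof}

We also let $d_{m,0}\in\hE(k_m)$ be the point with logarithm $py_m$. These points are compatible under the traces, and $d_{m,0}$ has a non-zero component at every character of $U_m$.

\begin{corollary}\label{cor:points}
Let $n\ge1$ and let $\chi$ be a character of $G_{m,n}$ of level $i\ge1$.
\begin{itemize}
\item[(a)] The $\chi$-component of $d_{m,n}$ in $\hE(k_{m,n})\otimes_{\Zp}\Qpb$ is non-zero if and only if $i\equiv n\pmod 2$.
\item[(b)] The traces of $d_{m+1,n}$ and $d_{m,n+2}$ to $k_{m,n}$ have the same $\chi$-components as $d_{m,n}$ and $-p\,d_{m,n}$ respectively.
\end{itemize}
\end{corollary}

\begin{proof}
The logarithm identifies $\hE(k_{m,n})\otimes_{\Zp}\Qp$ with $k_m\otimes_{\Qp}k_{0,n}$, and the elements of $k_m$ have no component of positive level. Both parts can now be read off from Lemma~\ref{lem:points} and the properties of $y_m$ and $\eta_i$ recorded above.
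\end{proof}

\subsection{Interpolation of the local conditions}

Let $\cG\to\Gamma\cong\Zp^k$ be any continuous homomorphism and let $\Lambda=\Zp[[\Gamma]]$. The level of a character of $\Gamma$ is that of its pullback to $\cG$.

The reduced curve has $p+1$ points and $\hE(\Qp)$ is torsion-free, so $E(\Qp)[p]=0$. Thus $H^i(\Qp,E[p])$ vanishes for $i\neq1$ and has dimension two for $i=1$. By (F1), the $\Lambda$-module $H^1(\Qp,T_\Gamma)$ is free of rank two, and its formation commutes with base change. In particular, a $\Lambda$-linear form $c$ on it specializes to a linear form on $H^1(\Qp,V_\chi)$ for every $\chi$. We say that $c$ is \emph{adapted to} $\chi$ if this specialization has kernel $H^1_f(\Qp,V_\chi)$.

\begin{proposition}\label{prop:col}
\begin{itemize}
\item[(a)] If $\gamma$ has trivial image in $\Gamma$, there is a linear form $\col^{\ur}$ on $H^1(\Qp,T_\Gamma)$ adapted to all characters.
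\item[(b)] If $\gamma$ has non-trivial image in $\Gamma$, there are linear forms $\col^0$ and $\col^1$ on $H^1(\Qp,T_\Gamma)$ such that $\col^\epsilon$ is adapted to all characters whose level is positive and congruent to $\epsilon$ modulo $2$. Moreover,
\[
\ker\col^0\cap\ker\col^1=0.
\]
\end{itemize}
\end{proposition}

\begin{proof}
By Shapiro's lemma, an element of $H^1(\Qp,T_\cG)$ is a corestriction-compatible family $z=(z_{m,n})$ with $z_{m,n}\in H^1(k_{m,n},T)$. Using the Kummer map and the Tate pairing over $k_{m,n}$, set
\[
P_{m,n}(z)=\sum_{g\in G_{m,n}}\langle g\,d_{m,n},z_{m,n}\rangle\, g\in\Zp[G_{m,n}].
\]
This is $\Zp[[\cG]]$-linear in $z$. If $\chi$ is a character of $G_{m,n}$, then $\chi(P_{m,n}(z))$ is, up to a non-zero constant, the pairing of $z_\chi$ with the $\chi^{-1}$-component of $d_{m,n}$. When this component is non-zero, it spans $H^1_f(\Qp,V_{\chi^{-1}})$, so the resulting linear form has kernel $H^1_f(\Qp,V_\chi)$ by (F2). For $m'\ge m$ and $n'\ge n$, the projection formula shows that the image of $P_{m',n'}(z)$ in $\Zp[G_{m,n}]$ is given by the formula for $P_{m,n}(z)$, with the trace of $d_{m',n'}$ in place of $d_{m,n}$.

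In particular, the $P_{m,0}$ define a map with values in $\Zp[[\cG]]/(\gamma-1)$. Its base change to $\Lambda$ proves (a).

For (b), put $X=\gamma-1$, let $\Phi_i$ be the $p^i$-th cyclotomic polynomial evaluated at $1+X$, and put
\[
\Omega_n=\prod_{\substack{1\le i\le n\\ i\equiv n\ (2)}}\Phi_i,\qquad R_{m,n}=\Zp[U_m][X]/(\Omega_n).
\]
Then $\Zp[G_{m,n}]=\Zp[U_m][X]/(X\Omega_{n-1}\Omega_n)$ for $n\ge1$. The ring $R_{m,n}$ is reduced and $\Zp$-free, so its elements are determined by their values at characters. By Corollary~\ref{cor:points}(a), $P_{m,n}(z)$ maps to zero in $R_{m,n-1}$. Hence
\[
Q_{m,n}(z)=P_{m,n}(z)/\Omega_{n-1}
\]
is a well-defined element of $R_{m,n}$. If $\chi$ has level at most $n$, then $\chi(\Phi_{n+1})=p$, so $\chi(\Omega_{n+1})=p\,\chi(\Omega_{n-1})$. Corollary~\ref{cor:points}(b) therefore shows that $Q_{m+1,n}(z)$ and $-Q_{m,n+2}(z)$ both map to $Q_{m,n}(z)$. We may thus define
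\[
\col^\epsilon(z)=\big((-1)^{\lfloor n/2\rfloor}Q_{m,n}(z)\big)_{m,n}\in\varprojlim_{m,\ n\equiv\epsilon\ (2)}R_{m,n}=\Zp[[\cG]].
\]
Let $\chi$ be a character of $G_{m,n}$ of level $n\ge1$ with $n\equiv\epsilon\pmod 2$. Then $\chi\circ\col^\epsilon$ is a non-zero multiple of $\chi\circ P_{m,n}$, so $\col^\epsilon$ is adapted to $\chi$ by Corollary~\ref{cor:points}(a). We obtain the forms over $\Lambda$ by base change.

It remains to show that the determinant $\delta\in\Zp[[\cG]]$ of $(\col^0,\col^1)$ has non-zero image in $\Lambda$. Suppose not. Choose a homomorphism $\Gamma\to\Zp$ that does not kill the image of $\gamma$, and let $\Gamma'$ be the image of $\cG$ in $\Zp$. Then $\Gamma'$ is the Galois group of a ramified $\Zp$-extension $\bigcup_n K_n$ of $\Qp$, and $\delta$ maps to zero in $\Zp[[\Gamma']]$. So some non-zero $z\in H^1(\Qp,T_{\Gamma'})$ is killed by both forms.

The element $(\gamma-1)z$ is still non-zero. Its specialization is zero at the characters of level $0$, and lies in $H^1_f$ at all the others. Since the cokernel of the Kummer map $E(K_n)\widehat\otimes\Zp\to H^1(K_n,T)$ is torsion-free, it follows that $(\gamma-1)z\in\varprojlim E(K_n)\widehat\otimes\Zp$. This contradicts (F3).
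\end{proof}

\section{Signed Selmer modules and Mordell--Weil groups}\label{S:selmer}

In this section, $L/F$ is a Galois extension with group $\Gamma\cong\Zp^k$, where $k\ge1$, and $\Lambda=\Zp[[\Gamma]]$. Let $S\subset\Sss$ be the set of supersingular primes that ramify in $L$. Each $v\in\Sss$ gives a homomorphism $\cG\to\Gamma$. We write $\col_v^{0}$ and $\col_v^{1}$ (if $v\in S$) or $\col_v^{\ur}$ (if $v\notin S$) for the forms of Proposition~\ref{prop:col}, composed with the localization map $\loc_v$.

\subsection{Selmer modules}

A \emph{sign vector} is an element $\fs=(s_v)$ of $(\ZZ/2\ZZ)^S$. We write $\vec e_v$ for the standard basis vectors and $\one$ for their sum. A character of $\Gamma$ \emph{has sign} $\fs$ if, for every $v\in S$, its level at $v$ is positive and congruent to $s_v$ modulo $2$.

\begin{defn}
The signed Selmer module $\cS^\fs$ is the kernel of the map
\begin{equation}\label{eq:selmer}
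H^1(G_\Sigma,T_\Gamma)\longrightarrow\prod_{w\in\Sord}H^1(F_w,\widetilde T_\Gamma)\times\prod_{v\in\Sss}\Lambda
\end{equation}
whose component at $v\in\Sss$ is $\col_v^{s_v}$ if $v\in S$ and $\col_v^{\ur}$ otherwise. Its $\Lambda$-rank is denoted by $r(\fs)$.
\end{defn}

For a character $\chi$ of $\Gamma$, let $\Sel(\chi)$ be the space of classes in $H^1(G_\Sigma,V_\chi)$ that lie in $H^1_f$ at all primes above $p$. Let $F_\chi$ be the cyclic extension of $F$ cut out by $\chi$, and let $E(\chi)$ be the $\chi$-eigenspace of $E(F_\chi)\otimes_\ZZ\Qpb$. The Kummer map embeds $E(\chi)$ in $\Sel(\chi)$, and the two are equal if $\sha(E/F_\chi)[p^\infty]$ is finite.

\begin{lemma}\label{lem:control}
There is a non-zero $f_0\in\Lambda$ with the following property. If $\chi$ has sign $\fs$ and $\chi(f_0)\ne0$, then $\Sel(\chi)$ has dimension $r(\fs)$ and is spanned by the classes $z_\chi$ with $z\in\cS^\fs$.
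\end{lemma}

\begin{proof}
Choose $f_0\ne0$ so that the following finitely many finitely generated modules become free over $\Lambda[1/f_0]$: all $H^i(G_\Sigma,T_\Gamma)$, all $H^i(F_w,\widetilde T_\Gamma)$ with $w\in\Sord$, and the kernel, image and cokernel of \eqref{eq:selmer} for every $\fs$. By (F1), the formation of these modules commutes with specialization at any $\chi$ with $\chi(f_0)\ne0$. If $\chi$ has sign $\fs$, the kernel of the specialization of \eqref{eq:selmer} is $\Sel(\chi)$, by (F2) and Proposition~\ref{prop:col}.
\end{proof}

\subsection{Active sign vectors}

The next lemma is where global points, as opposed to Selmer classes, are needed.

\begin{lemma}\label{lem:log}
Suppose that $E(\chi)\ne0$ and let $v\in\Sigma_p$. Then the localization maps $E(\psi)\to H^1_f(F_v,V_\psi)$ are non-zero for both $\psi=\chi$ and $\psi=\chi^{-1}$.
\end{lemma}

\begin{proof}
Let $g$ generate $\Gal(F_\chi/F)$, let $\Phi\in\QQ[Y]$ be the minimal polynomial of $\chi(g)$, and let $W$ be the kernel of $\Phi(g)$ on $E(F_\chi)\otimes\QQ$. By assumption $W\ne0$. A point of infinite order has non-zero image in $E(F_{\chi,u})\widehat\otimes\Qp$ for each $u\mid v$, so the equivariant map
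\[
W\otimes_\QQ\Qp\longrightarrow\bigoplus_{u\mid v}E(F_{\chi,u})\widehat\otimes\Qp
\]
is non-zero. As $\chi$ has $p$-power order, $\Phi$ is irreducible over $\Qp$. The image is thus a non-zero vector space over the field $\Qp[Y]/(\Phi)$, and every root of $\Phi$ is an eigenvalue of $g$ on it. This applies to $\chi(g)$ and to $\chi(g)^{-1}$.
\end{proof}

\begin{defn}
A sign vector $\fs$ is active if the characters $\chi$ of sign $\fs$ with $E(\chi)\ne0$ form a dense set.
\end{defn}

In the following proposition we compare two Selmer conditions that differ at one prime by means of the reciprocity law. This device is familiar from Kolyvagin's method (see \cite{MR}). A related alternation of the rank with the parity of the layer occurs for CM curves in anticyclotomic towers at inert primes (see \cite{AH}), where it is governed by root numbers.

\begin{proposition}\label{prop:flip}
Let $\fs$ be active, let $v\in S$ and put $\ft=\fs+\vec e_v$. Then
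\[
\loc_v(\cS^\fs)\ne0\qquad\text{and}\qquad\loc_v(\cS^\ft)=0.
\]
In particular, $\ft$ is not active.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the dense set of characters $\chi$ of sign $\fs$ with $E(\chi)\ne0$. It contains a character $\chi$ with $\chi(f_0)\ne0$. By Lemma~\ref{lem:log}, $\loc_v$ does not vanish on $\Sel(\chi)$. By Lemma~\ref{lem:control}, it does not vanish on $\cS^\fs$.

Now let $z\in\cS^\ft$ and let $\chi$ be any element of $\mathcal X$. Lemma~\ref{lem:log} provides $x\in E(\chi^{-1})$ such that $\loc_vx$ spans the line $H^1_f(F_v,V_{\chi^{-1}})$. The reciprocity law gives
\[
\sum_{w\in\Sigma}\langle\loc_wz_\chi,\loc_wx\rangle_w=0.
\]
The terms with $w\nmid p$ vanish by (F2). If $w\mid p$ and $w\neq v$, then $\loc_wz_\chi\in H^1_f(F_w,V_\chi)$, because $\fs$ and $\ft$ agree away from $v$. These terms vanish too. Hence so does the term at $v$, which means that $\loc_vz_\chi\in H^1_f(F_v,V_\chi)$. Since $\col_v^{s_v}$ is adapted to $\chi$, we get $\chi(\col_v^{s_v}(z))=0$.

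As $\mathcal X$ is dense, $\col_v^{s_v}(z)=0$. We also have $\col_v^{s_v+1}(z)=0$, by the definition of $\cS^\ft$. So $\loc_vz=0$ by Proposition~\ref{prop:col}(b).

Finally, if $\ft$ were active, the first assertion applied to $\ft$ would contradict the second.
\end{proof}

\begin{corollary}\label{cor:pair}
If $|S|$ is even and positive, there is a sign vector $\fs$ such that neither $\fs$ nor $\fs+\one$ is active.
\end{corollary}

\begin{proof}
Suppose that every pair $\{\fs,\fs+\one\}$ has an active member. If $\fs$ is active and $v\in S$, then $\fs+\vec e_v$ is not, so $\fs+\vec e_v+\one$ is. The set of active vectors is thus non-empty and stable under translation by each $\vec e_v+\one$. Fix $u\in S$. Since $|S|-1$ is odd,
\[
\sum_{v\ne u}(\vec e_v+\one)=(\one+\vec e_u)+\one=\vec e_u.
\]
So the set of active vectors is stable under translation by $\vec e_u$, contrary to Proposition~\ref{prop:flip}.
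\end{proof}

\section{Sign vectors of $\Zp$-extensions}\label{S:parity}

Let $v\in\Sigma_p$ be a prime with $F_v=\Qp$. The restriction of $\kappa\in\cH$ to a decomposition group at $v$ factors through $\cG$. Its value at $\gamma$ defines a linear form $\ell_v$ on $\cH$, and $\ell_v(\kappa)=0$ if and only if $\kappa$ is unramified at $v$. The integer $\rho$ of the introduction is the dimension of the span of the $\ell_v$ with $v\in\Sss$.

A non-zero subspace $\cK\subset\cH$ cuts out an extension $L/F$ as in \S\ref{S:selmer}, with $\Hom(\Gamma,\Qp)=\cK$. The $\Zp$-extensions inside $L$ are the points of $\PP(\cK)$, and the set $S=S(\cK)$ consists of the $v\in\Sss$ such that $\ell_v$ is non-zero on $\cK$.

\subsection{Realizable sign vectors}

We say that $\kappa\in\cK$ \emph{realizes} $\fs$ if $\ell_v(\kappa)\ne0$ and $\ord_p\ell_v(\kappa)\equiv s_v\pmod 2$ for all $v\in S$. This is an open condition on $\kappa$. If some $\kappa\in\cK$ satisfies it, $\fs$ is called \emph{realizable}.

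\begin{lemma}\label{lem:lines}
Let $F_\infty$ be the $\Zp$-extension cut out by a non-zero $\kappa\in\cK$.
\begin{itemize}
\item[(a)] If $\kappa$ realizes $\fs$, then for $n\gg0$ the characters of $\Gal(F_\infty/F)$ of order $p^n$ all have the same sign, which is alternately $\fs$ and $\fs+\one$ as $n$ increases.
\item[(b)] For each non-zero $f\in\Lambda$, there is a non-zero homogeneous polynomial $h_f$ on $\cK$ such that, whenever $h_f(\kappa)\ne0$, only finitely many characters of $\Gal(F_\infty/F)$ kill $f$.
\item[(c)] If $\fs$ is realizable, the characters of $\Gamma$ of sign $\fs$ are dense.
\end{itemize}
\end{lemma}

\begin{proof}
We may scale $\kappa$ so that $\kappa(\Gamma)=\Zp$; this at most exchanges $\fs$ and $\fs+\one$. A character of $\Gal(F_\infty/F)$ of order $p^n$ then has level $n-\ord_p\ell_v(\kappa)$ at $v$ for $n\gg0$, which gives (a).

For (b), write $\Lambda=\Zp[[X_1,\dots,X_k]]$, where $X_i=\gamma_i-1$ for a basis $(\gamma_i)$ of $\Gamma$. The map to $\Zp[[\Gal(F_\infty/F)]]=\Zp[[Y]]$ sends $X_i$ to $(1+Y)^{\kappa(\gamma_i)}-1$. Let $h_f(\kappa)$ be the value at $(\kappa(\gamma_i))_i$ of the lowest non-zero homogeneous part of $f$. It is a coefficient of the image of $f$ in $\Zp[[Y]]$, so we conclude by Weierstrass preparation.

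Finally, $h_f$ cannot vanish on a non-empty open subset of $\cK$, so (c) follows from (a) and (b).
\end{proof}

\subsection{Prescribing the parities of valuations}

\begin{proposition}\label{prop:parity}
Let $\cK$ be a finite-dimensional $\Qp$-vector space and $(\ell_v)_{v\in S}$ a family of linear forms on $\cK$, with $1\le|S|\le p$. For $A\subset S$, let $\rho(A)$ be the dimension of the span of $(\ell_v)_{v\in A}$. Suppose that
\begin{equation}\label{eq:half}
2\rho(A)>|A|\qquad\text{for every non-empty }A\subset S.
\end{equation}
Then for each $\fs\in(\ZZ/2\ZZ)^S$ there is $\kappa\in\cK$ such that $\ell_v(\kappa)\ne0$ and $\ord_p\ell_v(\kappa)\equiv s_v\pmod2$ for all $v\in S$.
\end{proposition}

\begin{proof}
Let $\theta$ be the minimum of $\rho(A)/|A|$ over the non-empty subsets $A$. It is a rational number greater than $1/2$. Fix a lattice $M\subset\cK$ on which all the $\ell_v$ are integral. For $a\in\ZZ_{\ge0}^S$, put $|a|=\sum_va_v$ and
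\[
M(a)=\{\kappa\in M:\ord_p\ell_v(\kappa)\ge a_v\text{ for all }v\in S\},\qquad p^{\lambda(a)}=[M:M(a)].
\]
If $e_v\in\ZZ^S$ is a standard basis vector, then $\lambda(a+e_v)-\lambda(a)$ is $0$ or $1$.

We claim that $\lambda(a)-\theta|a|$ is bounded below. If $(\ell_v)_{v\in B}$ is linearly independent, the image of $M$ in $\Zp^B$ has finite index. So there is a constant $c$ such that
\[
\lambda(a)\ge\sum_{v\in B}a_v-c
\]
for all $a$ and all such $B$. Given $a$, we choose $B$ by the greedy algorithm of matroid theory. The sets $A_t=\{v:a_v\ge t\}$ with $t\ge1$ form a chain, so we can arrange that $(\ell_v)_{v\in B\cap A_t}$ is a basis of the span of $(\ell_v)_{v\in A_t}$ for every $t$. Then
\[
\sum_{v\in B}a_v=\sum_{t\ge1}|B\cap A_t|=\sum_{t\ge1}\rho(A_t)\ge\theta\sum_{t\ge1}|A_t|=\theta|a|,
\]
which proves the claim.

As $\theta$ is rational, the function $\lambda(a)-\theta|a|$ attains a minimum on the set of $a\in\ZZ_{\ge0}^S$ that reduce to $\fs$ modulo $2$. Let $a$ be a point where it does. Comparing $a$ with $a+2e_v$, we find
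\[
\lambda(a+2e_v)-\lambda(a)\ge2\theta>1\qquad(v\in S).
\]
The left side is the sum of two increments, each at most $1$, so both are equal to $1$. In particular, each $M(a+e_v)$ has index $p$ in $M(a)$.

Let $k=\dim\cK$. The subgroups $M(a+e_v)$ define at most $p$ hyperplanes in $M(a)/pM(a)$, whose union has at most $1+p(p^{k-1}-1)<p^k$ elements. So some $\kappa\in M(a)$ lies in none of them. It satisfies $\ord_p\ell_v(\kappa)=a_v$ for all $v$.
\end{proof}

The last paragraph is the only place where the upper bound in (H2) is used. For the full space $\cH$, condition \eqref{eq:half} is a statement about ranks of matrices of $p$-adic logarithms of units. The next two lemmas obtain it without any transcendence theory, by passing to a subspace or by symmetry.

\begin{lemma}\label{lem:minimal}
Suppose that $2\rho\ge|\Sss|+2$. Then there is a subspace $\cK\subset\cH$ of dimension at least two such that $|S(\cK)|$ is even and positive, and the restrictions to $\cK$ of the forms $(\ell_v)_{v\in S(\cK)}$ satisfy \eqref{eq:half}.
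\end{lemma}

\begin{proof}
Choose a subspace $\cK_0\subset\cH$ of dimension $\rho$ on which the forms $\ell_v$ with $v\in\Sss$ have no common zero other than $0$. It satisfies the inequality
\begin{equation}\label{eq:excess}
2\dim\cK\ge|S(\cK)|+2.
\end{equation}
Let $\cK\subset\cK_0$ be a subspace of least dimension satisfying \eqref{eq:excess}, and put $S=S(\cK)$. Since $|S|\ge\dim\cK$, both numbers are at least $2$.

Let $A\subset S$ be non-empty, and let $\cK_A$ be the common kernel in $\cK$ of the $\ell_v$ with $v\in A$. It is a proper subspace of codimension $\rho(A)$, the rank being computed on $\cK$, and $S(\cK_A)\subset S\setminus A$. By minimality, $\cK_A$ violates \eqref{eq:excess}. Hence $2\dim\cK-2\rho(A)\le|S|-|A|+1$, that is,
\[
2\rho(A)-|A|\ge2\dim\cK-|S|-1\ge1.
\]
This is \eqref{eq:half}. When $A$ is a singleton, the left side equals $1$. So $|S|=2\dim\cK-2$, which is even.
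\end{proof}

\begin{lemma}\label{lem:fields}
Suppose that $F$ is totally imaginary of degree $d$ and that $p$ splits completely in $F$.
\begin{itemize}
\item[(a)] The forms $(\ell_v)_{v\in\Sigma_p}$ span a space of dimension at least $d/2+1$.
\item[(b)] If $F/\QQ$ is Galois, the forms $(\ell_v)_{v\in\Sigma_p}$ on $\cH$ satisfy \eqref{eq:half}.
\item[(c)] If $F$ is a CM field and $|\Sss|\ge2$, then $2\rho\ge|\Sss|+2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\iota_v:F\to\Qp$ be the embedding attached to $v$. By class field theory, $\kappa\mapsto(\ell_v(\kappa))_v$ identifies $\cH$ with the space of $(c_v)\in\Qp^{\Sigma_p}$ such that $\sum_vc_v\log_p\iota_v(u)=0$ for all $u\in\cO_F^\times$. The unit group has rank $d/2-1$, which gives (a).

For (b), choose $B\subset\Sigma_p$ such that $(\ell_v)_{v\in B}$ is linearly independent and $|B|=d/2+1$. The group $\Gal(F/\QQ)$ acts on $\cH$ and permutes the forms $\ell_v$ as it permutes the primes. So each translate $gB$ is again independent, and $\rho(A)\ge|A\cap gB|$. The action on $\Sigma_p$ being transitive, the average of $|A\cap gB|$ over $g$ is $|A||B|/d>|A|/2$.

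For (c), let $\bar v$ be the complex conjugate of $v$. For a unit $u$ we have $\log_p\iota_v(u)=\log_p\iota_{\bar v}(u)$ and $\sum_v\log_p\iota_v(u)=0$. So $\cH$ contains every $(c_v)$ for which $c_v+c_{\bar v}$ is independent of $v$. Suppose that $\Sss$ consists of $m$ pairs $\{v,\bar v\}$ and of $m'$ primes whose conjugates are ordinary. If $m>0$, then $\rho\ge m+m'+1$. If $m=0$, then $\rho=m'\ge2$. In both cases $2\rho\ge2m+m'+2$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

We first pass from ranks to finite generation by a standard argument.

\begin{lemma}\label{lem:fg}
Let $F_\infty/F$ be a $\Zp$-extension in which some $v\in\Sss$ ramifies. If $E(\chi)=0$ for all but finitely many characters $\chi$ of $\Gal(F_\infty/F)$, then $E(F_\infty)$ is finitely generated.
\end{lemma}

\begin{proof}
We have $E(F)[p]\subset E(F_v)[p]=0$, so $E(F_\infty)[p]=0$ because $F_\infty/F$ is a pro-$p$ extension. The inertia group of $v$ is open in $\Gal(F_\infty/F)$, so the primes of $F_\infty$ above $v$ have finite residue fields. Reduction at such a prime is injective on the torsion of order prime to $p$. Thus $E(F_\infty)_{\mathrm{tors}}$ is finite, of order $t$ say.

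By assumption, there is an $n$ such that every $P\in E(F_\infty)$ has a non-zero multiple in $E(F_n)$. For $g\in\Gal(F_\infty/F_n)$, the point $gP-P$ is then torsion, so $tP\in E(F_n)$. Multiplication by $t$ therefore maps $E(F_\infty)$ into a finitely generated group, with finite kernel.
\end{proof}

\begin{theorem}\label{thm:family}
Let $\cK\subset\cH$ be a subspace such that $|S(\cK)|$ is even and positive, and the forms $(\ell_v)_{v\in S(\cK)}$ on $\cK$ satisfy \eqref{eq:half}. Then there is a non-empty open subset of $\PP(\cK)$ whose members $F_\infty$ are ramified at all primes of $S(\cK)$ and have $E(F_\infty)$ finitely generated.
\end{theorem}

\begin{proof}
We apply \S\ref{S:selmer} to the extension cut out by $\cK$. By Corollary~\ref{cor:pair}, there is a sign vector $\fs$ such that $\fs$ and $\fs+\one$ are both inactive. As $\Lambda$ is a domain, there is a non-zero $f\in\Lambda$ that is killed by every character $\chi$ of sign $\fs$ or $\fs+\one$ with $E(\chi)\ne0$.

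By Proposition~\ref{prop:parity} and (H2), the elements $\kappa\in\cK$ that realize $\fs$ form a non-empty open set. So do those which in addition satisfy $h_f(\kappa)\ne0$. Let $F_\infty$ be cut out by such a $\kappa$. By Lemma~\ref{lem:lines}, all but finitely many characters $\chi$ of $\Gal(F_\infty/F)$ have sign $\fs$ or $\fs+\one$ and satisfy $\chi(f)\ne0$. For these characters $E(\chi)=0$, and Lemma~\ref{lem:fg} applies.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:B}]
Suppose that $2\rho\ge|\Sss|+2$. Apply Theorem~\ref{thm:family} to the subspace $\cK$ given by Lemma~\ref{lem:minimal}. Since $\dim\cK\ge2$, a non-empty open subset of $\PP(\cK)$ is uncountable. Together with Lemma~\ref{lem:fields}(c), this proves Theorem~\ref{thm:B}(a).

In the situations of Theorems~\ref{thm:A} and \ref{thm:B}(b), the prime $p$ splits completely in $F$ by (H1) and (H2). Theorem~\ref{thm:A} follows from Theorem~\ref{thm:B}(a) and Lemma~\ref{lem:fields}(a). Theorem~\ref{thm:B}(b) follows from Lemma~\ref{lem:fields}(b) and Theorem~\ref{thm:family} with $\cK=\cH$.
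\end{proof}

\begin{remark}
Theorem~\ref{thm:family} becomes false if equality is allowed in \eqref{eq:half}. Let $E$ be defined over $\QQ$, let $F$ be an imaginary quadratic field in which $p$ and all the bad primes split, and let $\cK$ be the anticyclotomic line. Then $|S|=2$ and $\rho(S)=1$, while the ranks are unbounded by the theorem of Cornut and Vatsal \cite{Co,Va}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $L=F_\infty$, so that $S=\{v\}$. By Proposition~\ref{prop:flip}, one of the two signs is inactive. A set of characters of $\Zp$ that is not dense is finite, by Weierstrass preparation. In view of Lemma~\ref{lem:lines}(a), we therefore have $E(\chi)=0$ for all $\chi$ of order $p^n$, provided that $n$ is large and of the appropriate parity. It remains to note that
\begin{equation}\label{eq:jump}
\rank E(F_n)-\rank E(F_{n-1})=\sum_{\chi\text{ of order }p^n}\dim E(\chi).\qedhere
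\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
In both cases $S=\Sss$ and every sign vector is realizable. In the first case this follows from Lemma~\ref{lem:fields}(b) and Proposition~\ref{prop:parity}, and in the second case it is clear. The hypothesis on Tate--Shafarevich groups gives $\Sel(\chi)=E(\chi)$ for all characters $\chi$ of $\Gal(L/F)$.

Suppose that $\fs$ is inactive, and let $f\ne0$ be killed by all $\chi$ of sign $\fs$ with $E(\chi)\ne0$. By Lemma~\ref{lem:lines}(c), some $\chi$ of sign $\fs$ satisfies $\chi(ff_0)\ne0$. Lemma~\ref{lem:control} then gives $r(\fs)=\dim E(\chi)=0$.

Suppose that $\fs$ is active, and let $v\in S$. The vector $\fs+\vec e_v$ is inactive by Proposition~\ref{prop:flip}, so $\cS^{\fs+\vec e_v}$ is torsion. This module contains the kernel of $\col_v^{s_v+1}:\cS^\fs\to\Lambda$. Hence $r(\fs)\le1$.

For a fixed $v$, the pairs $\{\fs,\fs+\vec e_v\}$ partition the sign vectors, and each contains an inactive one. So at least half of the modules are torsion.

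Finally, let $F_\infty$ be cut out by some $\kappa$ at which the polynomial $h_{f_0}\prod_{v\in S}\ell_v$ does not vanish. By Lemmas~\ref{lem:lines} and \ref{lem:control}, for $n\gg0$ the characters of order $p^n$ have a common sign $\fs$ and satisfy $\dim E(\chi)=r(\fs)\le1$. The last assertion follows from \eqref{eq:jump}.
\end{proof}

\end{document}
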